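\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\vol}{vol}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Gtop}{\Gamma_{\mathrm{top}}}
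\newcommand{\ctop}{\chi_{\mathrm{top}}}

\title{On the removal of outliers from asymptotically free matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X^N=(X_1^N,\dots,X_d^N)$ be any Hermitian matrices of size $N$ whose joint moments converge to those of a free semicircular system. We prove that one can add to each $X_i^N$ a Hermitian matrix of rank $o(N)$ so that the operator norm of every polynomial converges to its free limit. Thus the conclusion of the theorem of Haagerup and Thorbj\o rnsen on GUE matrices holds for every model of a semicircular system, up to a perturbation of small rank.

More generally, suppose that two strongly convergent families are asymptotically free, possibly with amalgamation over a nuclear algebra. We show that they become strongly asymptotically free after one of them is conjugated by a unitary $W_N$ with $\rk(W_N-I_N)=o(N)$. The rank is optimal: it can be taken $o(r_N)$ if and only if every self-adjoint polynomial has $o(r_N)$ outlying eigenvalues. The proof uses no random matrices.

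As consequences, every trace-preserving embedding of $C^*_r(\FF_d)$ into a tracial ultraproduct of matrix algebras lifts to the norm ultraproduct, and for $d\geq2$ Voiculescu's topological free entropy equals the free entropy for every self-adjoint generating tuple of $C^*_r(\FF_d)$.
\end{abstract}

\section{Introduction}

When a non-commutative polynomial is evaluated in several large matrices, one may ask where most of its eigenvalues lie, or where all of them lie. Free probability answers the first question. Voiculescu \cite{Vo91} proved that if $X^N$ is a tuple of independent GUE matrices and $x$ is a free semicircular system, then for every polynomial $P$,
\begin{equation}\label{weak}
\lim_{N\to\infty}\tr_N P(X^N)=\tau(P(x)),
\end{equation}
where $\tr_N$ is the normalized trace. This is convergence in distribution, and it is now known for a great variety of models. It does not see $o(N)$ of the eigenvalues, so it leaves room for \emph{outliers}, which are eigenvalues of $P(X^N)$ that stay away from the spectrum of $P(x)$.

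The second question was answered for GUE matrices by Haagerup and Thorbj\o rnsen \cite{HT}. They showed that almost surely, for every $P$,
\begin{equation}\label{strong}
\lim_{N\to\infty}\norm{P(X^N)}=\norm{P(x)}.
\end{equation}
Together, \eqref{weak} and \eqref{strong} are called strong convergence. Male \cite{Male} included deterministic matrices, Collins and Male \cite{CM} treated Haar unitary matrices, and Bordenave and Collins \cite{BC} treated random permutations. Collins, Guionnet and Parraud \cite{CGP} interpolated between GUE matrices and their free limit, which bounds the expected number of outliers of a polynomial with $M\times M$ coefficients by $O(M^3/N)$. Later methods \cite{BBvH,CGTV,CGV} cover many more ensembles and much larger coefficients. There are also $C^*$-algebraic constructions which produce new strongly convergent models from known ones \cite{GKMP,GJKPR}. We refer to \cite{vH} for a survey.

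Each of these results concerns specific models, and in general \eqref{weak} does not imply \eqref{strong}. The implication fails for spiked GUE matrices, and for Gaussian band matrices whose bandwidth diverges more slowly than $\log N$. It also fails for the regular representations of finite quotients of the free group $\FF_d$, $d\geq2$, because of the constant vector. It is therefore natural to ask how far an arbitrary model can be from a strongly convergent one.

For one Hermitian matrix the answer is immediate: move the outliers back, keeping the eigenvectors. For several matrices this does not work. We may only alter the generators, infinitely many polynomials must be treated at once, and a perturbation of small rank which removes some outliers may create others \cite{BBC}. The purpose of this paper is to show that, when the limit is free, all outliers can nevertheless be removed simultaneously.

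Throughout, $(r_N)$ is a sequence with $0<r_N\leq N$. If $X^N$ converges in distribution to $x$, we say that $X^N$ \emph{has $o(r_N)$ outliers} if, for every self-adjoint polynomial $P$ and every $\varepsilon>0$, the number of eigenvalues of $P(X^N)$ at distance more than $\varepsilon$ from the spectrum of $P(x)$ is $o(r_N)$. This always holds for $r_N=N$. The remaining terminology is recalled in Section \ref{framework}. Our main result is the following.

\begin{theorem}\label{main}
Consider
\begin{itemize}
\item finite families $a,b,\mathsf d$ in a $C^*$-probability space with a faithful trace, such that $\D=C^*(\mathsf d)$ is nuclear and $C^*(a,\mathsf d)$, $C^*(b,\mathsf d)$ are free over $\D$,
\item families $A^N,B^N,D^N$ of matrices of size $N$, such that $(A^N,D^N)$ converges strongly to $(a,\mathsf d)$ and $(B^N,D^N)$ converges strongly to $(b,\mathsf d)$.
\end{itemize}
Assume that $(A^N,B^N,D^N)$ converges in distribution to $(a,b,\mathsf d)$. Then there are unitary matrices $W_N$ such that
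\[
\rk(W_N-I_N)=o(N),\qquad \norm{W_ND_j^N-D_j^NW_N}\to0\ \text{ for all }j,
\]
and $(A^N,W_NB^NW_N^*,D^N)$ converges strongly to $(a,b,\mathsf d)$.

Moreover, one can take $\rk(W_N-I_N)=o(r_N)$ if and only if $(A^N,B^N,D^N)$ has $o(r_N)$ outliers.
\end{theorem}

Let us comment on this statement.
\begin{itemize}
\item The matrices are deterministic. For random matrices which satisfy the hypotheses almost surely, the theorem applies to almost every realization.
\item The main case is that of an empty family $\mathsf d$, where $\D=\C$ and freeness has its usual meaning. Finite-dimensional and commutative algebras are nuclear as well. These are the amalgams which arise for block matrices and for variance profiles.
\item For $\D=\C$, conjugating $B^N$ by a Haar unitary matrix also gives strong convergence \cite{CM}, but it erases the relative position of the two families. Here the given position is kept on a subspace of codimension $o(N)$.
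\item The theorem gives no rate in \eqref{strong}, and it does not decide whether a given model needs a correction. In particular it does not replace estimates such as those of \cite{HT,CGP}.
\end{itemize}

Applying Theorem \ref{main} to one matrix at a time gives the statement announced in the abstract. As in \cite{Male}, we allow an additional family $Z^N$, which is left untouched.

\begin{theorem}\label{freefam}
Consider
\begin{itemize}
\item variables $x_1,\dots,x_d$, each self-adjoint or unitary, and a finite family $z$, such that $x_1,\dots,x_d,z$ are free,
\item matrices $X^N=(X_1^N,\dots,X_d^N)$ of size $N$, Hermitian or unitary accordingly,
\item matrices $Z^N$ of size $N$ which converge strongly to $z$.
\end{itemize}
If $(X^N,Z^N)$ converges in distribution to $(x,z)$, then there are matrices $Y_i^N$, Hermitian or unitary accordingly, such that $\rk(X_i^N-Y_i^N)=o(N)$ and $(Y^N,Z^N)$ converges strongly to $(x,z)$. These ranks can be taken $o(r_N)$ if and only if $(X^N,Z^N)$ has $o(r_N)$ outliers.
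\end{theorem}

The possibility of such a correction does not depend on the choice of generators, and it can be expressed as a lifting property.

\begin{cor}\label{lift}
Let $\A$ be generated by finitely many free variables, each self-adjoint or unitary. For instance, $\A$ can be $C^*_r(\FF_d)$ or the $C^*$-algebra of a free semicircular system.
\begin{enumerate}
\item Let $y=(y_1,\dots,y_n)$ be self-adjoint elements of $\A$ which generate the von Neumann algebra $\A''$. If Hermitian matrices $Y^N$ converge in distribution to $y$, then there are Hermitian matrices $\tilde Y^N$ which converge strongly to $y$, with $\rk(Y_j^N-\tilde Y_j^N)=o(N)$.
\item Let $\omega$ be a free ultrafilter on the integers. Every trace-preserving $*$-homomorphism from $\A$ to the tracial ultraproduct of the algebras $\M_N(\C)$ along $\omega$ lifts to a $*$-homomorphism into their norm ultraproduct.
\end{enumerate}
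\end{cor}

The first part covers many tuples which are not free. By free monotone transport \cite{GS}, it applies to the free Gibbs laws of small perturbations of the quadratic potential, and to $q$-Gaussian systems for small $|q|$. Some assumption on the limit is needed: the generators of $\M_2(\C)$ have models in odd dimensions, but no strongly convergent ones.

The second part should be compared with the work of Schafhauser \cite{Sch}, who lifted tracial embeddings to norm ultraproducts for exact algebras satisfying the universal coefficient theorem, with a faithful \emph{amenable} trace. The trace of $C^*_r(\FF_d)$ is not amenable for $d\geq2$, and we do not know of an earlier result which lifts all of its embeddings.

Since every model can be corrected, one can also compare the volumes of the two kinds of models. Voiculescu \cite{Vo02} defined the topological free entropy $\ctop$ by using norms instead of moments in the definition of the free entropy $\chi$. He proved that $\ctop$ is at most the free capacity $\kappa$, which is the supremum of $\chi$ over all tracial states. He asked about equality, and used \cite{HT} to treat the semicircular system. We obtain equality for all generating tuples.

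\begin{theorem}\label{entropy}
For $y$ as in Corollary \ref{lift}, we have $\ctop(y)\geq\chi(y)$. If $d\geq2$ and the $C^*$-algebra generated by $y$ is $C^*_r(\FF_d)$ or that of $d$ free semicircular variables, then
\[
\ctop(y)=\kappa(y)=\chi(y).
\]
\end{theorem}

Finally, here is an example in which the rank is much smaller than the dimension.

\begin{cor}\label{quotients}
Let $G_n$ be finite quotients of $\FF_d$, and assume that the length $\ell_n$ of the shortest nontrivial word in the kernel tends to infinity. Let $0\leq h_n=o(\ell_n)$. Then the images of the generators in the regular representation of $G_n$ differ by matrices of rank $o(|G_n|e^{-h_n})$ from unitary matrices which converge strongly to free Haar unitaries.
\end{cor}

In particular, the existence of strongly convergent representations of $\FF_d$, which was the motivation of \cite{HT}, follows from residual finiteness.

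The proof combines several ideas from operator algebras. The rotation in Proposition \ref{rotation} is modelled on the homotopies of Cuntz \cite{Cuntz} and of Julg and Valette \cite{JV}, in the form used by Germain \cite{Ger} and by Fima and Germain \cite{FG} to compare the $K$-theory of full and reduced free products. Using a quasicentral approximate unit as the parameter of a homotopy goes back to Connes and Higson \cite{CH}. See \cite{ST} for an application of such homotopies to extensions of reduced free products, and \cite{CS} for homotopy lifting. Lemmas \ref{scalar} and \ref{copy} are matrix versions of the standard arguments behind Glimm's lemma and Voiculescu's absorption theorem, see \cite[Chapter 1]{BO}. Our contribution is to observe that the auxiliary representation required by the homotopy can be found inside the given matrices, and that only a subspace of small dimension has to move.

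Section \ref{framework} collects definitions and standard facts. Theorem \ref{main} is proved in Section \ref{proofmain}, which begins with an outline of the argument. The other results are deduced in Section \ref{consequences}.

\section{Framework and standard facts}\label{framework}

\subsection{Definitions from free probability}

The size $N$ runs through any sequence of integers tending to infinity. Polynomials are non-commutative polynomials in the variables and their adjoints. Algebras, subalgebras and representations are unital.

\begin{defi}
\begin{itemize}
\item A $C^*$-probability space $(\A,\tau)$ is a $C^*$-algebra with a tracial state, which we always assume to be faithful. We write $\A''$ for the von Neumann algebra generated by $\A$ on $L^2(\A,\tau)$. The norms $\norm{\cdot}_p$ refer to $\tau$ or to $\tr_N$.
\item A family $X^N$ converges in distribution to $x$ if \eqref{weak} holds for all polynomials. It converges strongly if \eqref{strong} holds as well.
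\item Let $\A$ be generated by $C^*$-subalgebras $\A_1,\A_2$ which contain a common $C^*$-subalgebra $\D$. Let $E:\A\to\D$ be a conditional expectation with $\tau\circ E=\tau$, and put $\A_i^\circ=\A_i\cap\ker E$. A \emph{reduced word} is a product $w=w_1\cdots w_n$ with $n\geq1$, $w_j\in\A_{i_j}^\circ$ and $i_j\neq i_{j+1}$. We say that $\A_1$ and $\A_2$ are \emph{free over $\D$} if there is such an $E$ which vanishes on all reduced words.
\item $\D$ is \emph{nuclear} if its identity map is a pointwise norm limit of compositions of completely positive maps $\D\to\M_n(\C)\to\D$.
\end{itemize}
\end{defi}

\begin{lemma}\label{basic}
Suppose that $X^N$ converges in distribution to $x$.
\begin{enumerate}
\item[(a)] $X^N$ has $o(N)$ outliers, and $\liminf_N\norm{P(X^N)}\geq\norm{P(x)}$ for all $P$.
\item[(b)] If the convergence is strong, then $X^N$ has $o(r_N)$ outliers for every $(r_N)$.
\item[(c)] Let $Y^N$ be bounded in norm, with $\rk(X_i^N-Y_i^N)=o(r_N)$. Then $Y^N$ converges in distribution to $x$, and it has $o(r_N)$ outliers if and only if $X^N$ does.
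\end{enumerate}
\end{lemma}

\begin{proof}
(a) For self-adjoint $P$, the empirical spectral measure of $P(X^N)$ converges weakly to the law of $P(x)$. Since $\tau$ is faithful, the support of this law is the spectrum of $P(x)$. This gives the first claim, and the second follows by considering $P^*P$.

(b) Let $h$ be the distance to the spectrum of $P(x)$. Polynomial approximation gives $\norm{h(P(X^N))}\to\norm{h(P(x))}=0$. So for given $P$ and $\varepsilon$ there is no outlier when $N$ is large.

(c) The matrix $\Delta=X_i^N-Y_i^N$ is bounded in every $L^p$, $p<\infty$. Hence $\norm{\Delta}_p\leq\norm{\Delta}_{2p}(\rk\Delta/N)^{1/2p}\to0$, and H\"older's inequality gives the first claim. Next, $P(X^N)-P(Y^N)$ has rank $o(r_N)$. By Weyl's inequalities, the numbers of eigenvalues of $P(X^N)$ and $P(Y^N)$ in an interval differ by at most twice this rank. The real numbers at distance more than $\varepsilon$ from a compact set form a finite union of intervals, and the second claim follows.
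\end{proof}

\subsection{Full and reduced free products}\label{products}

Let $\A$ be generated by separable subalgebras $\A_1,\A_2$ which are free over $\D$. Let $\F$ be their full amalgamated free product. By definition, a $*$-homomorphism on $\F$ is the same as a pair of $*$-homomorphisms on $\A_1$ and $\A_2$ which agree on $\D$. In particular there is a canonical surjection $q$, and we set
\[
q:\F\to\A,\qquad \I=\ker q.
\]
We regard $\A_1$, $\A_2$ and $\D$ as subalgebras of both $\F$ and $\A$, and we also write $\tau$ and $E$ for $\tau\circ q$ and $E\circ q$. The span $\F_0$ of $\D$ and of the reduced words is dense in $\F$.

For a reduced word $w=w_1\cdots w_n$ and $k\in\{1,2\}$, let $\nu_k(w)$ be the number of indices $j$ with $i_j\neq k$. We use the convention $0^0=1$. The next lemma is a special case of the results of \cite{BD}. We include the short proof available for traces.

\begin{lemma}\label{multiplier}
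For $k\in\{1,2\}$ and $c\in[0,1]$, there is a linear contraction $\Phi_{k,c}:\A\to\A$ which is the identity on $\D$ and satisfies $\Phi_{k,c}(w)=c^{2\nu_k(w)}w$ for every reduced word $w$. The range of $\Phi_{k,0}$ is contained in $\A_k$.
\end{lemma}

\begin{proof}
Take $k=1$. Let $\mathcal M$ be the tracial free product of $\A''$ and $\D''\otimes\C^2$ over $\D''$, where the trace on $\C^2$ gives mean $c$ to $u=(1,-1)$. We may assume $c<1$, so that this trace is faithful. Then $u$ is a self-adjoint unitary which commutes with $\D$, and $\A_1$, $\A_2$, $\D+\D u$ are free over $\D$.

Let $\alpha:\F\to\mathcal M$ be the identity on $\A_1$ and conjugation by $u$ on $\A_2$. For a reduced word $w$, substitute $u=c+(u-c)$ in $\alpha(w)$ and expand. One term is $c^{2\nu_1(w)}q(w)$. The others are multiples of reduced words in the three algebras with at least one letter $u-c$, and these are orthogonal to $\A$ in $L^2(\mathcal M)$.

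It follows that $\tau\circ\alpha=\tau\circ q$. The traces are faithful, so $\ker\alpha=\I$ and $\alpha$ induces a $*$-homomorphism $\A\to\mathcal M$. Its composition with the trace-preserving conditional expectation onto $\A''$ is a contraction with the required values on $\D$ and on reduced words. By density, its range lies in $\A$, and in $\A_1$ if $c=0$.
\end{proof}

Nuclearity will be used only through the following lemma, which is trivial when $\D=\C$.

\begin{lemma}\label{nuclear}
Assume that $\D$ is nuclear. Given a finite set $\Omega\subset\F$ and $\varepsilon>0$, there are finitely many elements $v_{lj}\in\F$ and $g_{lj}\in\D$ such that
\[
\Big\Vert E(w)-\sum_l\sum_{i,j}\tau(v_{li}^*wv_{lj})\,g_{li}^*g_{lj}\Big\Vert<\varepsilon\qquad\text{for all }w\in\Omega.
\]
\end{lemma}

\begin{proof}
Since $q$ is onto, we may work in $\A$. By nuclearity there are completely positive maps $\psi:\A\to\M_n(\C)$ and $\beta:\M_n(\C)\to\D$ with $\norm{\beta(\psi(w))-E(w)}<\varepsilon$ on $\Omega$. The Choi matrix $[\beta(e_{ij})]$ is positive in $\M_n(\D)$, so $\beta(e_{ij})=\sum_mg_{mi}^*g_{mj}$ for some $g_{mj}\in\D$.

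The functional $[w_{ij}]\mapsto\sum_{i,j}\psi(w_{ij})_{ij}$ is positive on $\M_n(\A)$. This algebra acts faithfully on $L^2(\A,\tau)^n$. By the Hahn--Banach theorem, the functional is a weak-$*$ limit of finite sums of vector functionals with vectors in the dense subspace $\A^n$. Hence the numbers $\psi(w)_{ij}$, $w\in\Omega$, can be approximated simultaneously by finite sums $\sum_s\tau(v_{si}^*wv_{sj})$. Insert these in $\beta(\psi(w))=\sum_{i,j}\psi(w)_{ij}\beta(e_{ij})$ and take $l=(s,m)$.
\end{proof}

\subsection{Sequences of matrices}

Let $\Q$ be the $C^*$-algebra of bounded sequences $(y_N)$, $y_N\in\M_N(\C)$, modulo the sequences which tend to $0$ in norm. Its norm is $\limsup_N\norm{y_N}$. Let $\J$ be the set of elements of $\Q$ which have a representative of rank $o(r_N)$. This is a self-adjoint two-sided ideal. We record the usual diagonal argument.

\begin{lemma}\label{diagonal}
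Let $F_1,F_2,\dots$ be polynomials in one variable and its adjoint, with coefficients in $\Q$. Let $y^{(k)}\in\J$ satisfy $\norm{y^{(k)}}\leq C$ and $\lim_k\norm{F_j(y^{(k)})}=0$ for every $j$. Then there is $y\in\J$ with $\norm{y}\leq C$ and $F_j(y)=0$ for every $j$. In particular $\J$ is closed.
\end{lemma}

\begin{proof}
Fix representatives of the coefficients. Fix also representatives $y_N^{(k)}$ of rank $o(r_N)$, rescaled to have norm at most $C$. Passing to a subsequence, we may assume that $\norm{F_j(y^{(k)})}<1/k$ for $j\leq k$. Choose $N_1<N_2<\cdots$ such that for $N\geq N_k$,
\[
\rk y_N^{(k)}\leq r_N/k,\qquad \max_{j\leq k}\big\Vert F_j(y_N^{(k)})\big\Vert<1/k.
\]
Then take $y_N=y_N^{(k)}$ for $N_k\leq N<N_{k+1}$. If $y'$ is in the closure of $\J$, the choice $F_j(y)=y-y'$ shows that $y'\in\J$.
\end{proof}

\section{Proof of the main result}\label{proofmain}

\subsection{Overview of the proof}

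Assume for this discussion that $\D=\C$. Since each family converges strongly, the matrices define a $*$-homomorphism $\sigma:\F\to\Q$. They converge strongly together exactly when $\sigma$ vanishes on $\I$. Thus $\sigma(\I)$ represents the outliers, and it consists of elements of small rank.

Suppose first that all outliers come from a small subspace $\K$ which is invariant under both families. By convergence in distribution, most vectors behave like the trace vector of $\A$. So there is an isometry $V$ from $\K$ onto a space of such vectors. Let $W$ exchange $\K$ and $V\K$, and conjugate the second family by $W$. Now only the first family acts on $\K$ as it did before, and only the second family acts in that way on $V\K$. Since neither family has outliers on its own, the outliers disappear.

In general there is no such invariant subspace, and a sharp cut would create new outliers along its boundary. We replace the projection onto $\K$ by an element $0\leq f\leq1$ of small rank which commutes with $\sigma$ and equals $1$ on the outliers (Lemma \ref{cutoff}). We construct the analogue of $V$ (Lemmas \ref{scalar} and \ref{copy}), and let $W$ be the rotation by the angle $\frac\pi2f$. Where $f=1$, this is the exchange above. Where $f<1$ there were no outliers, and we show that the rotation creates none, because its effect is given by the contractions of Lemma \ref{multiplier} (Proposition \ref{rotation}).

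\subsection{Proof of Theorem \ref{main}}

Write $X^N=(A^N,B^N,D^N)$ and $x=(a,b,\mathsf d)$. We use the notation of Section \ref{products} with $\A_1=C^*(a,\mathsf d)$ and $\A_2=C^*(b,\mathsf d)$. The matrices $X^N$ are bounded in norm, and strong convergence gives embeddings of $\A_1$ and $\A_2$ into $\Q$ which agree on $\D$. They define a $*$-homomorphism
\[
\sigma:\F\to\Q.
\]
In the next three lemmas we assume that $X^N$ has $o(r_N)$ outliers.

\begin{lemma}\label{cutoff}
There is $f\in\J$ such that
\begin{equation}\label{eqf}
0\leq f\leq1,\qquad f\text{ commutes with }\sigma(\F),\qquad (1-f)\sigma(\I)=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $P$ be a polynomial and $\varepsilon>0$. The spectral projection $\Pi_N$ of $P(X^N)^*P(X^N)$ for the interval $(\norm{P(x)}^2+\varepsilon,\infty)$ has rank $o(r_N)$, and $\norm{P(X^N)(I_N-\Pi_N)}^2\leq\norm{P(x)}^2+\varepsilon$. Therefore
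\[
\operatorname{dist}(\sigma(w),\J)\leq\norm{q(w)}
\]
whenever $w$ is a polynomial in the generators, and by density for all $w\in\F$. Since $\J$ is closed, $\sigma(\I)\subset\J$.

Every closed ideal of a separable $C^*$-algebra has a quasicentral approximate unit \cite{Arv}. That is, there are $e_k\in\I$ with $0\leq e_k\leq1$, such that $\norm{e_kw-we_k}\to0$ for $w\in\F$ and $\norm{(1-e_k)w'}\to0$ for $w'\in\I$. Apply Lemma \ref{diagonal} to $y^{(k)}=\sigma(e_k^{1/2})$ and to the polynomials $y^*y\sigma(w)-\sigma(w)y^*y$ and $(1-y^*y)\sigma(w')$, where $w$ and $w'$ run through countable dense subsets of $\F$ and $\I$. Then $f=y^*y$ satisfies \eqref{eqf}.
\end{proof}

Next we find subspaces on which the matrices behave as they do on the trace vector.

\begin{lemma}\label{scalar}
Let $p\in\J$ be represented by projections $p_N$ of rank $m_N=o(r_N)$, and let $L\geq1$. There are $S_1,\dots,S_L\in\J$ such that for all $w\in\F$ and all $l,l'$,
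\[
S_l^*\sigma(w)S_{l'}=\delta_{ll'}\,\tau(w)\,p,\qquad p\,\sigma(w)S_l=0.
\]
\end{lemma}

\begin{proof}
Fix $k$, and let $\Lambda_k$ be the set of monomials of degree at most $k$. It is finite, contains $1$ and is stable under taking adjoints. For $N$ large, we choose unit vectors $\xi_1,\dots,\xi_{Lm_N}\in\C^N$ one after the other so that, for all $M\in\Lambda_k$,
\begin{itemize}
\item $\xi_j$ is orthogonal to $M(X^N)p_N\C^N$ and to $M(X^N)\xi_i$ for $i<j$,
\item $|\langle M(X^N)\xi_j,\xi_j\rangle-\tau(M(x))|\leq1/k$.
\end{itemize}
To see that this is possible, note that the first condition defines a subspace $H$ of codimension at most $(L+1)|\Lambda_k|m_N=o(N)$. For $\xi$ uniform on the unit sphere of $H$, the mean of $\langle M(X^N)\xi,\xi\rangle$ is the normalized trace of the compression of $M(X^N)$ to $H$. This equals $\tau(M(x))+o(1)$, uniformly over such subspaces $H$. The variance is at most $\norm{M(X^N)}^2/\dim H$. By Chebyshev's inequality, some $\xi$ satisfies the second condition as soon as $N$ exceeds a threshold which does not depend on $j$.

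Since $\Lambda_k$ is stable under adjoints, $\langle M(X^N)\xi_i,\xi_j\rangle=0$ for all $i\neq j$, and $p_NM(X^N)\xi_j=0$. Divide the vectors into $L$ groups of size $m_N$. Let $S_{l,N}$ send an orthonormal basis of $p_N\C^N$ to the $l$-th group and vanish on $\ker p_N$. Then for $M\in\Lambda_k$,
\[
\norm{S_{l,N}^*M(X^N)S_{l',N}-\delta_{ll'}\tau(M(x))p_N}\leq1/k,\qquad p_NM(X^N)S_{l,N}=0.
\]
These matrices have rank $m_N$ and norm at most $1$ for every $k$. Letting $k=k(N)$ tend to infinity slowly enough, we obtain the identities for all monomials, and hence for all $w\in\F$.
\end{proof}

\begin{lemma}\label{copy}
Let $f$ be as in Lemma \ref{cutoff}. There is $T\in\J$ such that for all $w\in\F$,
\begin{equation}\label{eqT}
T^*\sigma(w)T=f^2\sigma(E(w)),\qquad f\sigma(w)T=0.
\end{equation}
\end{lemma}

\begin{proof}
Choose a representative of $f$ of rank $o(r_N)$, and let $p_N$ be the projections onto its ranges. Then $pf=fp=f$. Let $\Omega\subset\F$ be a finite set containing $1$, and let $\varepsilon\in(0,1)$. Take $v_{lj},g_{lj}$ from Lemma \ref{nuclear}, and then $S_l$ from Lemma \ref{scalar}. Put
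\[
T'=\sum_{l,j}\sigma(v_{lj})\,S_l\,f\,\sigma(g_{lj})\in\J.
\]
For every $w\in\F$ we have $f\sigma(w)T'=0$. Since $f$ commutes with $\sigma(\D)$, we also have
\[
T'^*\sigma(w)T'=f^2\,\sigma\Big(\sum_l\sum_{i,j}\tau(v_{li}^*wv_{lj})\,g_{li}^*g_{lj}\Big).
\]
For $w\in\Omega$, this is within $\varepsilon$ of $f^2\sigma(E(w))$. In particular $\norm{T'}^2\leq2$. Let $\Omega$ increase to a countable dense subset of $\F$, let $\varepsilon\to0$, and apply Lemma \ref{diagonal}.
\end{proof}

The following proposition is the central step. It concerns operators on a Hilbert space and involves no asymptotics.

\begin{prop}\label{rotation}
Let $\sigma$ be a representation of $\F$ on a Hilbert space $\HH$, and let $f,T$ be bounded operators which satisfy \eqref{eqf} and \eqref{eqT}. Then the unitary
\[
W=\exp\Big(\frac\pi2(T-T^*)\Big)
\]
commutes with $\sigma(\D)$. Moreover, the representation $\rho$ of $\F$ defined by
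\[
\rho(w)=\sigma(w)\ \text{ for }w\in\A_1,\qquad \rho(w)=W\sigma(w)W^*\ \text{ for }w\in\A_2
\]
vanishes on $\I$.
\end{prop}

\begin{proof}
For $g\in\D$, put $\Delta=\sigma(g)T-T\sigma(g)$. By \eqref{eqT}, the four terms of $\Delta^*\Delta$ are equal to $f^2\sigma(g^*g)$ with signs $+,-,-,+$, so $\Delta=0$. Thus $T$, $T^*$ and $W$ commute with $\sigma(\D)$, and $\rho$ is well defined.

\medskip\noindent\emph{Step 1. Reduction to a constant angle.}
Let $e$ be the projection onto $\overline{f\HH}$. It commutes with $\sigma(\F)$. Since $T^*T=f^2$, the polar decomposition of $T$ is $T=Vf$ with $V^*V=e$, and \eqref{eqT} becomes
\begin{equation}\label{eqV}
V^*\sigma(w)V=e\,\sigma(E(w)),\qquad e\,\sigma(w)V=0.
\end{equation}
Put $f_n=\lfloor nf\rfloor/n$ and $T_n=Vf_n$. Then $f_n$ is the identity on $\ker(1-f)$, which contains $\sigma(\I)\HH$. So $f_n$ satisfies \eqref{eqf}, and $(f_n,T_n)$ satisfies \eqref{eqT} by \eqref{eqV}. Since $T_n\to T$ in norm, the associated representations satisfy $\rho_n(w)\to\rho(w)$ for $w\in\F_0$, and hence for all $w\in\F$. We may therefore assume that
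\[
f=\sum_jt_je_j,
\]
a finite sum with $t_j\in(0,1]$ and with mutually orthogonal projections $e_j$ which commute with $\sigma(\F)$.

Let $\K_j=e_j\HH$, and let $\RR_j$ be the closed span of $\sigma(\F)V\K_j$. These spaces are $\sigma$-invariant, and by \eqref{eqV} they are all mutually orthogonal. The unitary $W$ preserves each $\K_j\oplus\RR_j$ and is the identity on the orthogonal complement of their sum. On that complement $\rho=\sigma$ and $f=0$, so $\rho(\I)$ vanishes there by \eqref{eqf}.

It remains to treat one space $\K_j\oplus\RR_j$, and we drop the index $j$. Put $c=\cos(\pi t/2)$ and $s=\sin(\pi t/2)>0$. For $\xi\in\K$,
\begin{equation}\label{eqW}
W\xi=c\,\xi+s\,V\xi,\qquad W^*\xi=c\,\xi-s\,V\xi,
\end{equation}
and $W$ is the identity on the orthogonal complement of $\K\oplus V\K$ in $\K\oplus\RR$.

\medskip\noindent\emph{Step 2. Two compressions of $\rho$.}
Define isometries $J_1,J_2:\K\to\K\oplus V\K$ by $J_1\xi=\xi$ and $J_2\xi=W\xi$. They satisfy $J_1^*J_2=J_2^*J_1=c$. For $i=1,2$, let $\LL_i$ be the closed span of the vectors $\sigma(w)V\xi$, where $\xi\in\K$ and $w$ is a reduced word whose first letter is in $\A_i^\circ$. By freeness and \eqref{eqV}, $\LL_i$ is orthogonal to $\K\oplus V\K$. Hence $W$ is the identity on $\LL_i$, and $J_1^*,J_2^*$ vanish on $\LL_i$.

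If $w\in\A_i^\circ$, then $\sigma(w)$ preserves $\K$ and maps both $V\K$ and $\LL_{3-i}$ into $\LL_i$. Together with \eqref{eqW}, this gives for $\xi\in\K$
\[
\rho(w)J_i\xi=J_i\sigma(w)\xi,\qquad
\rho(w)J_{3-i}\xi\in c\,J_i\sigma(w)\xi+\LL_i,\qquad
\rho(w)\LL_{3-i}\subset\LL_i.
\]
Now let $w=w_1\cdots w_n$ be a reduced word with $w_j\in\A_{i_j}^\circ$, and let $k\in\{1,2\}$. Applying these relations letter by letter, from right to left, we get
\[
\rho(w)J_k\xi\in c^m J_{i_1}\sigma(w)\xi+\LL_{i_1},
\]
where $m$ is the number of changes of value in the sequence $(i_1,\dots,i_n,k)$. The sequence $(k,i_1,\dots,i_n,k)$ changes value $2\nu_k(w)$ times. Therefore
\begin{equation}\label{compression}
J_k^*\rho(w)J_k=c^{2\nu_k(w)}\,\sigma(w)|_{\K}.
\end{equation}
For $g\in\D$ we have $J_k^*\rho(g)J_k=\sigma(g)|_{\K}$, since $W$ commutes with $\sigma(\D)$.

\medskip\noindent\emph{Step 3. The compressions are bounded by the reduced norm.}
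We claim that for $k=1,2$ and $w\in\F$,
\begin{equation}\label{bound}
\norm{J_k^*\rho(w)J_k}\leq\norm{q(w)}.
\end{equation}
It suffices to consider $w\in\F_0$. If $t<1$, then $\sigma(\I)$ vanishes on $\K$ by \eqref{eqf}. So the restriction of $\sigma$ to $\K$ is $\bar\sigma\circ q$ for a representation $\bar\sigma$ of $\A$, and \eqref{compression} says that
\[
J_k^*\rho(w)J_k=\bar\sigma\big(\Phi_{k,c}(q(w))\big).
\]
If $t=1$, then $c=0$ and $\Phi_{k,0}(q(w))\in\A_k$. In this case the same formula holds with $\bar\sigma$ the representation of $\A_k$ on $\K$ given by $\sigma$. In both cases \eqref{bound} follows from Lemma \ref{multiplier}.

\medskip\noindent\emph{Step 4. Conclusion.}
Let $\mathcal N$ be the space of vectors of $\K\oplus\RR$ which are annihilated by $\rho(\I)$. It is closed, and it is $\rho$-invariant because $\I$ is an ideal. For $w\in\I$, applying \eqref{bound} to $w^*w$ gives $\rho(w)J_k=0$. Since $s>0$, it follows that
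\[
\mathcal N\supset J_1\K+J_2\K=\K\oplus V\K.
\]
On $\K\oplus\RR$, the operators $W-1$ and $W^*-1$ take their values in $\K\oplus V\K$. So $\mathcal N$ is invariant under $W$ and $W^*$, and hence under $\sigma(\F)$. It thus contains $\RR$, and $\mathcal N=\K\oplus\RR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X^N$ has $o(r_N)$ outliers. Take $f$ and $T$ from Lemmas \ref{cutoff} and \ref{copy}, and let $(T_N)$ be a representative of $T$ of rank $o(r_N)$. The matrix
\[
W_N=\exp\Big(\frac\pi2(T_N-T_N^*)\Big)
\]
is unitary, and $\rk(W_N-I_N)\leq2\rk T_N=o(r_N)$. Put $Y^N=(A^N,W_NB^NW_N^*,D^N)$.

Represent $\Q$ faithfully on a Hilbert space and apply Proposition \ref{rotation}. Its first assertion gives $\norm{W_ND_j^N-D_j^NW_N}\to0$. Its second assertion says that the $*$-homomorphism $\rho:\F\to\Q$ defined by $Y^N$ factors through $\A$. Hence for every polynomial $P$,
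\[
\limsup_{N\to\infty}\norm{P(Y^N)}\leq\norm{P(x)}.
\]
By Lemma \ref{basic}(c), $Y^N$ converges in distribution to $x$, and Lemma \ref{basic}(a) gives the matching lower bound. So $Y^N$ converges strongly.

By Lemma \ref{basic}(a), this argument always applies with $r_N=N$, which proves the first part of the theorem. Conversely, if there is a correction of rank $o(r_N)$, then $X^N$ has $o(r_N)$ outliers by Lemma \ref{basic}(b) and (c).
\end{proof}

\section{Consequences}\label{consequences}

\subsection{Proof of Theorem \ref{freefam}}

By Lemma \ref{basic}, the condition on outliers is necessary, and it holds for $r_N=N$. So assume that $(X^N,Z^N)$ has $o(r_N)$ outliers.

For every $\varepsilon>0$, only $o(r_N)$ eigenvalues of $X_i^N$ are at distance more than $\varepsilon$ from the spectrum of $x_i$. In the unitary case, this is seen by approximating the distance to the spectrum by a real trigonometric polynomial. The same then holds for some sequence $\varepsilon_N\to0$. Replace these eigenvalues by a fixed point of the spectrum of $x_i$, keeping the eigenvectors. The resulting matrix $\hat X_i^N$ converges strongly to $x_i$. By Lemma \ref{basic}(c), $(\hat X^N,Z^N)$ converges in distribution to $(x,z)$ and has $o(r_N)$ outliers.

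We now proceed by induction on $i$. Suppose that $Y_1^N,\dots,Y_{i-1}^N$ differ from $\hat X_1^N,\dots,\hat X_{i-1}^N$ by matrices of rank $o(r_N)$, and that $A^N=(Y_1^N,\dots,Y_{i-1}^N,Z^N)$ converges strongly. By Lemma \ref{basic}(c), the family $(A^N,\hat X_i^N)$ converges in distribution to the corresponding free family and has $o(r_N)$ outliers. Apply Theorem \ref{main} with $B^N=\hat X_i^N$ and $\D=\C$, and put $Y_i^N=W_N\hat X_i^NW_N^*$. This matrix is of the same type as $X_i^N$, it differs from $\hat X_i^N$ by a matrix of rank $o(r_N)$, and $(A^N,Y_i^N)$ converges strongly. \qed

\subsection{Proof of Corollary \ref{lift}}

Let $x_1,\dots,x_d$ be the free generators of $\A$. Choose self-adjoint $h_i\in\A''$ with $x_i=h_i$ or $x_i=\exp(\mathbf{i}h_i)$. Let $R$ exceed all $\norm{h_i}$ and $\norm{y_j}$, and let $\phi$ be the nearest point projection of the real line onto $[-R,R]$.

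\medskip\noindent\emph{First part.}
Replacing $Y_j^N$ by $\phi(Y_j^N)$ is a perturbation of rank $o(N)$, so we may assume that $Y^N$ is bounded in norm. We begin by extending $Y^N$ to a model of $(x,y)$. Since $y$ generates $\A''$, there are self-adjoint polynomials $Q_{i,k}$ with $Q_{i,k}(y)\to h_i$ in $L^2$ as $k\to\infty$. A $1$-Lipschitz function is $1$-Lipschitz for the $L^2$ norm on self-adjoint elements, so $\phi(Q_{i,k}(y))\to h_i$ in $L^2$ as well. For fixed $k$, polynomial approximation shows that $((\phi(Q_{i,k}(Y^N)))_i,Y^N)$ converges in distribution to $((\phi(Q_{i,k}(y)))_i,y)$.

Let $k=k(N)$ tend to infinity slowly enough, and exponentiate where necessary. This gives bounded matrices $X^N$, Hermitian or unitary, such that $(X^N,Y^N)$ converges in distribution to $(x,y)$. By Theorem \ref{freefam} and Lemma \ref{basic}(c), we may assume moreover that $X^N$ converges strongly to $x$.

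This defines an embedding $\A\to\Q$. Let $\hat Y_j^N$ be Hermitian representatives of the image of $y_j$. If $P$ is a polynomial with $\norm{y_j-P(x)}\leq\varepsilon$, then
\[
\limsup_N\big\Vert\hat Y_j^N-P(X^N)\big\Vert\leq\varepsilon,\qquad \lim_N\norm{Y_j^N-P(X^N)}_2\leq\varepsilon.
\]
Hence $\Delta_j^N=\hat Y_j^N-Y_j^N$ tends to $0$ in $L^2$. It follows that $\hat Y^N$ converges in distribution to $y$, and then strongly by Lemma \ref{basic}(a).

Choose $\delta_N>0$ with $\delta_N\to0$ and $\norm{\Delta_j^N}_2\leq\delta_N^2$. At most $\delta_N^2N$ eigenvalues of $\Delta_j^N$ exceed $\delta_N$ in modulus. Let $\tilde Y_j^N$ be the sum of $Y_j^N$ and of the corresponding spectral part of $\Delta_j^N$. Then $\rk(\tilde Y_j^N-Y_j^N)=o(N)$ and $\Vert\tilde Y_j^N-\hat Y_j^N\Vert\leq\delta_N$, so $\tilde Y^N$ converges strongly to $y$.

\medskip\noindent\emph{A uniform version.}
Let $\Gamma_R(N,m,\gamma)$ be the set of $n$-tuples of Hermitian matrices of size $N$ and norm at most $R$ whose moments of degree at most $m$ are within $\gamma$ of those of $y$. Let $\PP$ be a finite set of polynomials, always assumed to contain the coordinates. Let $\Gtop(N,\PP,\varepsilon)$ be the set of Hermitian tuples $Y$ such that $\big|\norm{P(Y)}-\norm{P(y)}\big|\leq\varepsilon$ for all $P\in\PP$. Then the following holds.
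\begin{quote}
$(*)$ For all $R,\PP,\varepsilon$ and $\eta>0$, there are $m,\gamma,N_0$ such that for $N\geq N_0$, every element of $\Gamma_R(N,m,\gamma)$ differs from an element of $\Gtop(N,\PP,\varepsilon)$ by matrices of rank at most $\eta N$.
\end{quote}
Indeed, otherwise there would be counterexamples in $\Gamma_R(N_k,k,1/k)$ with $N_1<N_2<\cdots$. They would converge in distribution to $y$, in contradiction with the first part.

\medskip\noindent\emph{Second part.}
Let $y$ consist of the real and imaginary parts of the $x_i$. Let $Y^N$ be bounded Hermitian representatives of its image in the tracial ultraproduct. Let $(\PP_k)$ increase to the set of polynomials with coefficients in $\mathbb Q[\mathbf{i}]$. Let $k(N)$ be the largest $k\leq N$ such that $Y^N$ differs from some $\tilde Y^N\in\Gtop(N,\PP_k,1/k)$ by matrices of rank at most $N/k$, and fix such a $\tilde Y^N$. If there is no such $k$, put $k(N)=0$ and $\tilde Y^N=Y^N$.

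By $(*)$, $k(N)\to\infty$ along $\omega$. Therefore $y\mapsto(\tilde Y^N)$ extends to an isometric $*$-homomorphism from $\A$ to the norm ultraproduct. It lifts the given one, because $\Vert\tilde Y_j^N-Y_j^N\Vert_2\to0$ along $\omega$. \qed

\subsection{Proof of Theorem \ref{entropy}}

For sets $\Sigma_N$ of $n$-tuples of Hermitian matrices of size $N$, put
\[
\operatorname{ent}(\Sigma_N)=\limsup_{N\to\infty}\Big(\frac1{N^2}\log\vol\Sigma_N+\frac n2\log N\Big),
\]
where the volume is taken for the inner product given by the unnormalized trace. The two entropies are
\[
\chi(y)=\sup_R\inf_{m,\gamma}\operatorname{ent}(\Gamma_R(N,m,\gamma)),\qquad
\ctop(y)=\inf_{\PP,\varepsilon}\operatorname{ent}(\Gtop(N,\PP,\varepsilon)).
\]
Fix $R$, $\PP$ and $\varepsilon\in(0,1)$, and put $K=R+1+\max_j\norm{y_j}$. There is $\delta\in(0,1)$, independent of $N$, such that every Hermitian tuple within operator norm distance $\delta$ of $\Gtop(N,\PP,\varepsilon/2)$ belongs to $\Gtop(N,\PP,\varepsilon)$. Let $\eta\in(0,1)$, and take $m,\gamma,N_0$ from $(*)$ applied with $\varepsilon/2$.

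A Hermitian matrix of norm at most $K$ and rank at most $k=\lfloor\eta N\rfloor$ can be written $KGH^*$, where $G$ and $H$ are $N\times k$ contractions. The contractions form the unit ball of a normed space of real dimension $2Nk$, which has a $\delta/(2K)$-net of cardinality at most $(6K/\delta)^{2Nk}$. Taking Hermitian parts, we find at most $(6K/\delta)^{4\eta N^2}$ Hermitian matrices such that each matrix of the above kind is within $\delta$ of one of them.

By $(*)$, for $N\geq N_0$ the set $\Gamma_R(N,m,\gamma)$ is therefore covered by at most $(6K/\delta)^{4n\eta N^2}$ translates of $\Gtop(N,\PP,\varepsilon)$. Hence
\[
\inf_{m,\gamma}\operatorname{ent}(\Gamma_R(N,m,\gamma))\leq\operatorname{ent}(\Gtop(N,\PP,\varepsilon))+4n\eta\log(6K/\delta).
\]
Since $K$ and $\delta$ do not depend on $\eta$, we can let $\eta\to0$. Taking the infimum over $\PP,\varepsilon$ and the supremum over $R$ gives $\chi(y)\leq\ctop(y)$.

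For $d\geq2$, the algebra $C^*_r(\FF_d)$ and the $C^*$-algebra of $d$ free semicircular variables have a unique tracial state \cite{Pow,Avi}. So $\kappa(y)=\chi(y)$ if $y$ generates one of them. Voiculescu's inequality $\ctop(y)\leq\kappa(y)$ from \cite{Vo02} completes the proof. \qed

\subsection{Proof of Corollary \ref{quotients}}

Put $N=|G_n|$. Let $U^N$ be the images of the generators in the regular representation of $G_n$, and let $u$ be free Haar unitaries. The moments of $U^N$ and $u$ agree in all degrees less than $\ell_n$.

Let $P$ be self-adjoint, let $\varepsilon>0$, and let $K$ be the sum of the moduli of the coefficients of $P$. Choose a real polynomial $Q$ such that $|Q|\leq1$ on the spectrum of $P(u)$, and $|Q|\geq2$ at the points of $[-K,K]$ at distance at least $\varepsilon$ from it. If $2j\deg Q\deg P<\ell_n$, then the number of eigenvalues of $P(U^N)$ at such points is at most
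\[
4^{-j}N\tr_N\big(Q(P(U^N))^{2j}\big)=4^{-j}N\,\tau\big(Q(P(u))^{2j}\big)\leq4^{-j}N.
\]
This number is thus $O(Ne^{-c\ell_n})$ for some $c=c(P,\varepsilon)>0$, and in particular it is $o(Ne^{-h_n})$. Theorem \ref{freefam} applies with $r_N=Ne^{-h_n}$. \qed

\end{document}
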